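\documentclass[a4paper,11pt]{report}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{Fact}[thm]{Fact}
\newtheorem{Proposition}[thm]{Proposition}
\newtheorem{Definition}[thm]{Definition}
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Corollary}[thm]{Corollary}
\newtheorem{Question}{Question}

\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\BMM}{\mathsf{BMM}}
\newcommand{\BPFA}{\mathsf{BPFA}}
\newcommand{\MA}{\mathsf{MA}_{\aleph_1}}
\newcommand{\NS}{\mathrm{NS}_{\omega_1}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\res}{\mathord{\upharpoonright}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\Col}{Col}

\title{Projective Wellorders and Bounded Martin's Maximum}
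\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, given an inaccessible limit of strong cardinals, there is a stationary set preserving forcing which makes Bounded Martin's Maximum true, even in its strong form $\BMM^{++}$. This axiom is therefore weaker in consistency strength than a single Woodin cardinal. If $M_1^{\#}$ exists, we further obtain a model of $\BMM^{++}$ with a lightface $\Sigma^1_4$ wellorder of the reals. The complexity of the wellorder is optimal.
\end{abstract}

\section*{Introduction}

This paper is concerned with two questions about Bounded Martin's Maximum: how strong it is, and whether it allows a projective wellorder of the reals.

Martin's Maximum, introduced by M. Foreman, M. Magidor and S. Shelah \cite{FMS}, is the forcing axiom for the posets which preserve stationary subsets of $\omega_1$. Its bounded form $\BMM$ only asks for filters meeting antichains of size at most $\aleph_1$. By a theorem of J. Bagaria \cite{Bag}, $\BMM$ says that these posets do not change the $\Sigma_1$-theory of $H(\omega_2)$. It already implies $2^{\aleph_0}=\aleph_2$, as S. Todor\v{c}evi\'c proved in \cite{Tod}.

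The bounded forcing axioms for proper and for semiproper posets are equiconsistent with a reflecting cardinal, by M. Goldstern and S. Shelah \cite{GS}. R. Schindler discovered that $\BMM$ is much stronger. It implies that every set has a sharp \cite{Sch04}, and even that every set lies in an inner model with a strong cardinal \cite{Sch06}. The best upper bound we know of is due to H. Woodin, who obtained $\BMM$ in a $\PP_{\max}$-extension. His construction uses infinitely many Woodin cardinals (see \cite[Section 10.3]{W}). To our knowledge it has remained open whether $\BMM$ yields an inner model with a Woodin cardinal, and even whether it implies projective determinacy. It does neither.

\begin{thm}\label{main}
Assume that $\delta$ is an inaccessible limit of strong cardinals. Then there is a stationary set preserving poset which forces $\BMM^{++}$ and $\delta=\omega_2$.
\end{thm}

The proof starts from Shelah's argument for the saturation of $\NS$, in the form in which it underlies S. Hoffelner's thesis \cite{Ho}. There a stationary set preserving poset is admitted to the iteration only if it is semiproper. A collapse turns any failure of semiproperness into a stationary subset of $\omega_1$, and a strong embedding is used to refute the failure. We apply this idea to an arbitrary stationary set preserving poset which follows the collapse. What comes out is that the reflections of the poset below a strong cardinal are semiproper ``almost everywhere'' with respect to a measure. We let the generic choose one of the reflections and iterate these choices in the manner of Prikry forcing.

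The second question belongs to the study of definability under forcing axioms. A. Caicedo \cite{Cai} obtained projective wellorders together with the bounded semiproper forcing axiom. Caicedo and S. Friedman \cite{CF} derived a $\Sigma^1_3$ wellorder from $\BPFA$ and $\omega_1=\omega_1^L$; for recent work with Martin's Axiom see \cite{Ho26}. Hoffelner \cite{Ho} (see also \cite{FH}) got a $\Sigma^1_4$ wellorder with $\NS$ saturated, by running Shelah's iteration over $M_1$ and using the coding of Caicedo and B. Veli\v{c}kovi\'c \cite{CV}. These methods did not reach $\BMM$, since no way was known to force it over so small an inner model. Theorem \ref{main} provides one.

\begin{thm}\label{wo}
Assume that $M_1^{\#}$ exists. Then there is a model of $\ZFC+\BMM^{++}$ in which the reals have a lightface $\Sigma^1_4$ wellorder.
\end{thm}

Here we follow the plan of \cite{Ho}. The countable initial segments of $M_1$ stay definable and supply a ladder system, the reals are coded relative to this ladder system, and the relevant information is localized in one real. The result cannot be improved. By G. Hjorth \cite{Hj}, there is no $\mathbf{\Sigma}^1_3$ wellorder if $\MA$ holds and all reals have sharps, and $\BMM$ implies both hypotheses.

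The first chapter fixes the terminology and states what we need about $M_1$. The second chapter proves Theorem \ref{main} and uses no inner model theory. The third chapter proves Theorem \ref{wo} and closes with some questions.

\chapter{Preliminaries}

\section{$\BMM^{++}$ and pure semiproperness}

All posets have a largest element $1$, and $q\le p$ means that $q$ is stronger. A poset is \emph{stationary set preserving}, or ssp, if it preserves $\omega_1$ and all stationary subsets of $\omega_1$. We take $\Col(\omega_1,\lambda)$ to be the tree $\lambda^{<\omega_1}$, so that it is isomorphic to each of its cones.

Write $\HH$ for the structure $(H(\omega_2),\in,\NS)$. If $V[G]$ is an ssp extension, then $\HH^V$ is a transitive substructure of $\HH^{V[G]}$. Hence $\Sigma_1$ statements pass from the former to the latter.

\begin{Definition}
$\BMM^{++}$ is the following assertion. If $\varphi$ is a $\Sigma_1$ formula of the language of $\HH$, $a\in H(\omega_2)$, and some ssp poset forces $\HH\models\varphi(a)$, then $\HH\models\varphi(a)$.
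\end{Definition}

Without the predicate $\NS$ this is $\BMM$, by \cite{Bag}. It implies $\BPFA$ and hence $\MA$.

Let $X\prec H(\theta)$ be countable with $\PP\in X$. Recall that $q\in\PP$ is \emph{$(X,\PP)$-semigeneric} if $q\Vdash\dot\alpha\in X$ for every name $\dot\alpha\in X$ for an element of $\omega_1^V$. Our posets will have semigeneric conditions only in a certain part.

\begin{Definition}
Let $\PP$ be a poset with a distinguished set of conditions, called pure, which contains $1$. Then $\PP$ is purely semiproper if the following holds for all large regular $\theta$. Whenever $X\prec H(\theta)$ is countable and contains $\PP$ and the set of pure conditions, every pure $p\in X$ has a pure $(X,\PP)$-semigeneric extension.
\end{Definition}

As with semiproperness, it is enough to check this for club many $X$ and one large $\theta$. We call a condition $(p,\dot q)$ of a two step iteration pure if $p$ is pure and forces that $\dot q$ is pure.

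\begin{Lemma}\label{basic}
Let $\PP$ be purely semiproper.
\begin{enumerate}
\item If $\dot\QQ$ is forced to be purely semiproper, then $\PP*\dot\QQ$ is purely semiproper.
\item No pure condition of $\PP$ forces that $\omega_1^V$ is countable, or that a given stationary $S\subset\omega_1$ is nonstationary.
\end{enumerate}
\end{Lemma}

\begin{proof}
For 1, let $(p,\dot q)\in X$ be pure and let $p'\le p$ be pure and semigeneric. Then $p'$ forces that $X[\dot G]\prec H(\theta)[\dot G]$ and $X[\dot G]\cap\omega_1^V=X\cap\omega_1^V$. Let $\dot q'$ name a pure $(X[\dot G],\dot\QQ)$-semigeneric extension of $\dot q$. Then $(p',\dot q')$ is pure and semigeneric for $X$.

For 2, let $p$ be pure, let $\dot f$ name a function from $\omega$ to $\omega_1^V$, and let $\dot C$ name a club in $\omega_1^V$. Pick $X$ containing these objects with $\alpha=X\cap\omega_1\in S$. A semigeneric extension of $p$ forces that $\dot f$ is bounded by $\alpha$ and that $\alpha\in\dot C$.
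\end{proof}

\section{The countable initial segments of $M_1$}

Assume that $M_1^{\#}$ exists, and let $M_1$ be the canonical inner model with one Woodin cardinal. It satisfies $\mathsf{CH}$, and its canonical wellorder $<_{M_1}$ end-extends the canonical wellorders of its initial segments. Beyond this we need one consequence of J. Steel's work \cite{St}; see \cite[Section 1.2]{Ho}.

\begin{Fact}\label{mice}
There is a $\Pi^1_2$ formula which, in every $\omega_1$-preserving generic extension of $M_1$, defines a set $I$ of reals with the following properties. Every element of $I$ codes a countable initial segment of $M_1$, and the heights of these segments are cofinal in $\omega_1$.
\end{Fact}

\chapter{$\BMM^{++}$ from strong cardinals}

\section{Introduction}

In this chapter we prove Theorem \ref{main}. We first describe the route.

The obvious plan is to list all $\Sigma_1$ statements and to force each of them, if possible, with an ssp poset. This breaks down at limit stages, since iterations of ssp posets can collapse $\omega_1$. We therefore assign a strong cardinal $\kappa$ to each statement. Instead of one poset for the statement, we use a measure on the set of all such posets in $V_\kappa$. A condition is pure if it still allows almost all of these posets.

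A condition in the iteration may be impure at finitely many coordinates. This does no harm, because at a limit stage these coordinates lie in a proper initial segment, which is ssp by induction. On the remaining tail the condition is pure. A Prikry lemma shows that countable ordinals can be decided without losing purity, and then the usual fusion for semiproper forcing can be carried out with pure conditions.

Several of the tools are old. Lottery sums are used as in \cite{Ham}. Full supports with finitely many impure coordinates, and the scheme of proof of Lemma \ref{prikry}, come from M. Magidor's iteration of Prikry forcing \cite{Mag}, \cite{Git}. Clause 3 of Definition \ref{iteration} is a form of Shelah's revised countable support, and iterations with a pure extension relation also occur in \cite[Chapter XIV]{Sh}.

\section{The lottery forcings}

\begin{Definition}
Let $\mu$ be an ultrafilter on a set $\RR$ of posets. The conditions of $\LL(\mu)$ are the functions $p$ such that $\emptyset\ne\dom(p)\subset\RR$ and $p(R)\in R$ for all $R\in\dom(p)$. We let $q\le p$ if $\dom(q)\subset\dom(p)$ and $q(R)\le_R p(R)$ for all $R\in\dom(q)$.

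A condition $p$ is pure if $\dom(p)\in\mu$. It is passive if $p(R)=1_R$ for all $R\in\dom(p)$, and active otherwise.
\end{Definition}

The conditions with a one element domain are dense. So $\LL(\mu)$ picks some $R\in\RR$ and forces with it, and $p$ forces a statement if and only if $\{(R,p(R))\}$ forces it for every $R\in\dom(p)$. In particular $\LL(\mu)$ is ssp if all elements of $\RR$ are. If $\RR=\{R\}$, then $\LL(\mu)$ is just $R$ and every condition is pure.

The next proposition is the only place where strong cardinals are used. The argument with the set $T$ is adapted from the proof of the saturation of $\NS$; compare \cite{FMS} and \cite[Section 1.3]{Ho}.

\begin{Proposition}\label{lottery}
Let $\kappa$ be strong, $\lambda<\kappa$, $a\in H(\omega_2)$, and let $\varphi$ be a $\Sigma_1$ formula. Suppose that
\[\QQ=\Col(\omega_1,2^{\kappa})*\dot\SSS\]
forces $\HH\models\varphi(a)$, where $\dot\SSS$ is forced to be ssp. Let $\RR$ be the set of ssp posets in $V_\kappa$ which force $\HH\models\varphi(a)$ and $|\lambda|\le\aleph_1$. Then there is a $\kappa$-complete ultrafilter $\mu$ on $\RR$ such that $\LL(\mu)$ is purely semiproper.
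\end{Proposition}

\begin{proof}
Pick a limit ordinal $\rho$ with $\QQ\in V_\rho$, and an elementary $j:V\to M$ with critical point $\kappa$, $j(\kappa)>\rho$ and $V_\rho\subset M$. The model $M$ contains $\QQ$, all its subsets and all nice $\QQ$-names for subsets of $\omega_1$. Moreover $j$ fixes $a$ and $\lambda$. Hence $\QQ\in j(\RR)$, and
\[\mu:=\{Z\subset\RR : \QQ\in j(Z)\}\]
is a $\kappa$-complete ultrafilter on $\RR$.

Let $\mathcal N$ be the set of functions $f$ on $\RR$ such that each $f(R)\in V_\kappa$ is an $R$-name for a countable ordinal. Both $\mathcal N$ and $\LL(\mu)$ are subsets of $V_{\kappa+1}$. For pure $p$ and for $f\in\mathcal N$ put
\[p^*:=j(p)(\QQ),\qquad f^*:=j(f)(\QQ).\]
Then $p^*\in\QQ$, and $f^*$ is a $\QQ$-name for a countable ordinal. Let $T$ be the set of countable $x\subset V_{\kappa+1}$ such that $x\cap\omega_1$ is an ordinal and, for some pure $p\in x$,
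\begin{itemize}
\item[$(*)$] no $q\le p^*$ forces that $f^*<x\cap\omega_1$ for all $f\in x\cap\mathcal N$.
\end{itemize}

We claim that $T$ is nonstationary. Otherwise, by pressing down, a single $p$ witnesses $(*)$ for all $x$ in a stationary $T'\subset T$. Let $g*g'$ be $\QQ$-generic with $p^*\in g*g'$. Since the collapse is proper, $T'$ is stationary in $V[g]$. There $V_{\kappa+1}^V$ is the union of a continuous increasing chain $(x_\alpha:\alpha<\omega_1)$ of countable sets, so
\[S:=\{\alpha<\omega_1 : x_\alpha\in T'\text{ and }x_\alpha\cap\omega_1=\alpha\}\]
is stationary. As $\dot\SSS$ is ssp, $S$ is stationary in $V[g*g']$ as well. In this model, club many $\alpha$ satisfy $(f^*)^{g*g'}<\alpha$ for all $f\in x_\alpha\cap\mathcal N$. Take such an $\alpha$ in $S$. The set $x_\alpha$ lies in $V$, so some $q\le p^*$ in $g*g'$ forces all these inequalities. This contradicts $(*)$ and proves the claim.

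Thus for club many countable $X\prec H(\theta)$ we have $\mu\in X$ and $x:=X\cap V_{\kappa+1}\notin T$. Fix such an $X$, let $\alpha=X\cap\omega_1$, and let $p\in X$ be pure. Let $Z$ be the set of those $R\in\dom(p)$ for which there is a $q_R\le_R p(R)$ with
\[q_R\Vdash_R f(R)<\alpha\quad\text{for all }f\in x\cap\mathcal N.\]
Since $x$ is countable, $j(x\cap\mathcal N)=\{j(f):f\in x\cap\mathcal N\}$. Therefore $x\notin T$ gives $\QQ\in j(Z)$. So $q:=(q_R:R\in Z)$ is a pure extension of $p$.

Finally let $\dot\alpha\in X$ be an $\LL(\mu)$-name for a countable ordinal. Below $\{(R,1_R)\}$ it is equivalent to an $R$-name $f(R)\in V_\kappa$. By elementarity the function $f$ can be taken in $X$, so $f\in x\cap\mathcal N$. Hence $q\Vdash\dot\alpha<\alpha$, and $q$ is semigeneric.
\end{proof}

Note that the set $Z$ depends on $X$. We do not claim that any single element of $\RR$ is semiproper.

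\section{The definition of the iteration}

Let $\delta$ be an inaccessible limit of strong cardinals. For $\xi<\delta$ we define recursively $\lambda_\xi:=\sup_{\eta<\xi}\kappa_\eta$, and we let $\kappa_\xi$ be the least strong cardinal above $\lambda_\xi$. Fix a bookkeeping function $h:\delta\to V_\delta$ which takes every element of $V_\delta$ as a value unboundedly often.

The factors of the iteration have the form $\dot\LL_\xi=\LL(\dot\mu_\xi)$. We first describe the supports. As usual, names are drawn from a set of representatives of small rank.

\begin{Definition}\label{iteration}
For $\gamma\le\delta$, the poset $\PP_\gamma$ consists of the functions $p$ with domain $\gamma$ which satisfy the following.
\begin{enumerate}
\item For $\xi<\gamma$, $p\res\xi\in\PP_\xi$ and $p(\xi)$ is a $\PP_\xi$-name for an element of $\dot\LL_\xi$.
\item For all but finitely many $\xi<\gamma$, $p\res\xi$ forces that $p(\xi)$ is pure.
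\item There are $\PP_\xi$-names $\dot n_\xi$ for natural numbers, $\xi<\gamma$, called labels, such that for $\xi<\eta<\gamma$
\[p\res\eta\Vdash\text{if $p(\xi)$ and $p(\eta)$ are both active, then }\dot n_\xi\ne\dot n_\eta.\]
\end{enumerate}
We let $q\le p$ if $q\res\xi\Vdash q(\xi)\le p(\xi)$ for all $\xi<\gamma$. We say that $p$ is pure (passive) on an interval if, for all $\xi$ in the interval, $p\res\xi$ forces that $p(\xi)$ is pure (passive). It is pure if it is pure on its whole domain.
\end{Definition}

So a condition may shrink the measure one sets at all coordinates, but along any generic it is active only countably often.

If $p\in\PP_\gamma$ and $r\le p\res\beta$ is in $\PP_\beta$, then $r^\frown p\res[\beta,\gamma)\in\PP_\gamma$: use even labels below $\beta$ and odd labels from $\beta$ on. Thus $\PP_\beta$ is a complete suborder of $\PP_\gamma$. We write $G_\beta$ for its generic filter.

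In $V[G_\beta]$ let $\PP_{\beta\gamma}$ be the iteration of $(\dot\LL_\xi:\beta\le\xi<\gamma)$ formed by the same three clauses. We have the usual factorization:
\begin{itemize}
\item[$(\dagger)$] For $\beta\le\eta\le\gamma$, the map $p\mapsto(p\res\eta,p\res[\eta,\gamma))$ is a dense embedding of $\PP_{\beta\gamma}$ into $\PP_{\beta\eta}*\dot\PP_{\eta\gamma}$. Up to equivalence, its range contains every pair $(r,\dot q)$ such that $r$ forces $\dot q$ to be pure, and the pure conditions correspond to the pure pairs.
\end{itemize}
This is seen by induction on $\gamma$, as for full supports. Given $(r,\dot q)$, choose a name for a sequence of labels for $\dot q$. For each $\xi\in[\eta,\gamma)$, translate $\dot q(\xi)$ and its label into $\PP_{\beta\xi}$-names, and separate the labels of $r$ and $\dot q$ by parity. The resulting sequence satisfies clauses 1 and 3. It satisfies clause 2 once $r$ decides the finite set of impure coordinates of $\dot q$. If $r$ forces that $\dot q$ is pure, then $r$ does so already. We use $(\dagger)$ freely, and we regard $p\res[\eta,\gamma)$ as an element of $\PP_{\eta\gamma}$ whenever $p\res\eta$ is in the generic.

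Now we define the factors. Inductively $\PP_\xi\in V_{\kappa_\xi}$, so $\kappa_\xi$ is still strong in $V[G_\xi]$. In this model we distinguish two cases.
\begin{enumerate}
\item[(i)] Suppose that $h(\xi)=(\varphi,\dot a)$, where $\varphi$ is $\Sigma_1$, $\dot a$ is a $\PP_\eta$-name for some $\eta\le\xi$, and $a=\dot a^{G_\eta}\in H(\omega_2)$. Suppose further that $\HH\models\varphi(a)$ is forced by some poset $\Col(\omega_1,2^{\kappa_\xi})*\dot\SSS$ with $\dot\SSS$ ssp. Then $\mu_\xi$ is an ultrafilter given by Proposition \ref{lottery} for $\kappa_\xi$, $\lambda_\xi$, $a$ and $\varphi$.
\item[(ii)] Otherwise $\mu_\xi$ is the ultrafilter on $\{\Col(\omega_1,2^{\kappa_\xi})\}$, so $\LL_\xi$ is this collapse.
\end{enumerate}
In both cases $\LL_\xi$ has rank below $\kappa_{\xi+1}$, which keeps the induction going. Also the following hold in $V[G_\xi]$:
\begin{enumerate}
\item[(a)] $\LL_\xi$ is ssp and purely semiproper;
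\item[(b)] $\mu_\xi$ is a $\kappa_\xi$-complete ultrafilter on a set of size at most $\kappa_\xi$;
\item[(c)] $\LL_\xi$ forces $|\lambda_\xi|\le\aleph_1$.
\end{enumerate}

\section{Pure decision}

\begin{Lemma}\label{prikry}
Let $\beta\le\gamma\le\delta$. In $V[G_\beta]$, let $p\in\PP_{\beta\gamma}$ be pure and let $\dot\nu$ be a $\PP_{\beta\gamma}$-name for an ordinal below $\lambda$.
\begin{enumerate}
\item If $\lambda=\omega_1^V$, then there are a pure $q\le p$ and $\nu<\lambda$ with $q\Vdash\dot\nu=\nu$.
\item If $\lambda$ is regular in $V$ and greater than all $\kappa_\xi$ with $\xi<\gamma$, then there are a pure $q\le p$ and $\nu<\lambda$ with $q\Vdash\dot\nu\le\nu$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\Phi(\nu)$ be the statement $\dot\nu=\nu$ in the first case and $\dot\nu\le\nu$ in the second. Let $\beta\le\xi\le\gamma$, and consider an extension $V[G_\xi]$ of $V[G_\beta]$ by a generic containing $p\res\xi$. Call $\nu<\lambda$ a \emph{value at $\xi$} if some pure extension of $p\res[\xi,\gamma)$ in $\PP_{\xi\gamma}$ forces $\Phi(\nu)$. Assume for a contradiction that there is no value at $\beta$.

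Work in such a $V[G_\xi]$ with $\xi<\gamma$, and suppose that there is no value at $\xi$. Let $Z_\xi$ be the set of $R\in\dom(p(\xi))$ for which there are $r_R\le_R p(\xi)(R)$ and $\nu_R<\lambda$ with
\[\{(R,r_R)\}\Vdash_{\LL_\xi}\nu_R\text{ is a value at }\xi+1.\]
We claim that $Z_\xi\notin\mu_\xi$. Otherwise there is a set $Z\subset Z_\xi$ in $\mu_\xi$ on which we can take all $\nu_R$ equal to one $\nu$. In the first case this follows from the completeness of $\mu_\xi$. In the second case we take the supremum of the $\nu_R$, which is below $\lambda$ because $\lambda$ is still regular and $|Z_\xi|\le\kappa_\xi$. Now $(r_R:R\in Z)$ is a pure extension of $p(\xi)$ which forces that $\nu$ is a value at $\xi+1$. Followed by a name for a witnessing condition, it shows by $(\dagger)$ that $\nu$ is a value at $\xi$. This proves the claim.

Let $p'(\xi)$ name the restriction of $p(\xi)$ to $\dom(p(\xi))\setminus Z_\xi$ in the situation just described, and $p(\xi)$ in any other situation. We have only shrunk domains, so the labels of $p$ work for $p'$. Thus $p'$ is a pure condition below $p$.

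We show by induction on $\xi\in[\beta,\gamma]$ that $p'\res\xi$ forces that there is no value at $\xi$. For $\xi=\beta$ this is our assumption, and the successor step is immediate from the definition of $Z_\xi$. Let $\xi>\beta$ be a limit, and suppose that $r\le p'\res\xi$ forces that a certain $\nu$ is a value at $\xi$. By clause 2 of Definition \ref{iteration} there is an $\eta\in[\beta,\xi)$ such that $r$ is pure on $[\eta,\xi)$. Then $r\res\eta$ forces that $\nu$ is a value at $\eta$, as witnessed by $r\res[\eta,\xi)$ followed by a name for a witness at $\xi$. Since $r\res\eta\le p'\res\eta$, this contradicts the induction hypothesis.

Hence $p'$ forces that there is no value at $\gamma$. But $\PP_{\gamma\gamma}$ is trivial, so the interpretation of $\dot\nu$ is always a value at $\gamma$.
\end{proof}

\section{The iteration preserves stationary sets}

\begin{Proposition}\label{preservation}
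For $\beta<\gamma\le\delta$ the following hold in $V[G_\beta]$.
\begin{enumerate}
\item $\PP_{\beta\gamma}$ is purely semiproper.
\item $\PP_{\beta\gamma}$ is ssp.
\item If $\gamma=\delta$ or $\cf^V(\gamma)=\omega_1$, then every pure condition of $\PP_{\beta\gamma}$ has a pure extension which is passive on a nonempty final segment of $\gamma$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We argue by induction on $\gamma$, for all $\beta$ and all generics at once. The successor step follows from (a), $(\dagger)$ and Lemma \ref{basic}. Let $\gamma$ be a limit. By induction $\omega_1$ is preserved at all earlier stages.

We start with 1. By $(\dagger)$, Lemma \ref{basic} and the induction hypothesis, we may replace $\beta$ by any larger ordinal below $\gamma$. If $\cf^V(\gamma)\le\kappa_\eta$ for some $\eta<\gamma$, then by (c) the cofinality of $\gamma$ is at most $\omega_1$ in $V[G_{\eta+2}]$. So we may assume that one of the following holds:
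\begin{enumerate}
\item[(A)] $\cf(\gamma)\le\omega_1$ in $V[G_\beta]$;
\item[(B)] $\cf^V(\gamma)>\kappa_\xi$ for all $\xi<\gamma$.
\end{enumerate}
In either case we can apply Lemma \ref{prikry} along a cofinal map into $\gamma$. It shows that, for $\beta\le\xi<\gamma$, any $\PP_{\xi\gamma}$-name for an ordinal below $\gamma$ can be bounded below $\gamma$ by a pure extension of a given pure condition.

Work in $V[G_\beta]$. Let $X\prec H(\theta)$ be countable and contain the iteration, $\beta$, $\gamma$ and $G_\beta$. Let $p\in X$ be a pure condition of $\PP_{\beta\gamma}$. List the names in $X$ for elements of $\omega_1$ as $(\dot\alpha_n:n<\omega)$. Put $\gamma^*:=\sup(X\cap\gamma)$, and fix ordinals $\beta=\gamma_0<\gamma_1<\cdots$ in $X\cap\gamma$ with supremum $\gamma^*$. Write $X_n$ for the extension of $X$ by the generic for $\PP_{\beta\gamma_n}$. Then
\begin{itemize}
\item[$(\ddagger)$] $X_n\cap\omega_1=X\cap\omega_1$ implies $X_n\cap\gamma\subset\gamma^*$.
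\end{itemize}
In case (A) this holds because $X$ contains a cofinal map from $\omega$ or $\omega_1$ into $\gamma$. In case (B) it holds because $\PP_{\beta\gamma_n}$ has size less than $\cf(\gamma)$, so that the possible values of a name in $X$ have a bound in $X\cap\gamma$.

We construct pure $(X,\PP_{\beta\gamma_n})$-semigeneric conditions $q_n$ with $q_{n+1}\res\gamma_n=q_n$. Along with them we construct $\PP_{\beta\gamma_n}$-names for pure conditions $p_n\in\PP_{\gamma_n\gamma}$ and for labels of $p_n$. We omit the dots on these names and put $p_{-1}:=p$. The condition $q_n$ is to force the following.
\begin{enumerate}
\item[(I)] $p_n$ and its sequence of labels are in $X_n$, and $p_n\le p_{n-1}\res[\gamma_n,\gamma)$.
\item[(II)] $p_n\Vdash\dot\alpha_n\in X$.
\item[(III)] $p_n$ forces: if $0\le m<n$, $\xi\ge\gamma^*$ and $p_m(\xi)$ is active, then the label of $p_m$ at $\xi$ is greater than $n$.
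\item[(IV)] $q_{n+1}\res[\gamma_n,\gamma_{n+1})\le p_n\res\gamma_{n+1}$.
\end{enumerate}

Let $q_0$ be the empty condition. Given $q_n$ and the $p_m$ for $m<n$, work in an extension $V[G_{\gamma_n}]$ by a generic containing $q_n$. By (I) and (IV) at the earlier steps, the parts of the $p_m$ below $\gamma_n$ lie in the generic, and $p_{n-1}\res[\gamma_n,\gamma)\in X_n$ extends their remaining parts. Consider the set of $\xi\ge\gamma_n$ at which some $p_m$ with $0\le m<n$ is active and has a label $\le n$. By clause 3 of Definition \ref{iteration}, $p_{n-1}\res[\gamma_n,\gamma)$ forces this set to be finite. So $X_n$ contains a name $\dot\nu$ for an ordinal below $\gamma$ which this condition forces to bound the set.

Apply Lemma \ref{prikry} twice inside $X_n$. We get a pure $p_n\le p_{n-1}\res[\gamma_n,\gamma)$ in $X_n$ which decides $\dot\alpha_n$ and bounds $\dot\nu$ below $\gamma$. Choose labels for $p_n$ in $X_n$. The decided value lies in $X_n\cap\omega_1=X\cap\omega_1$. The least bound lies in $X_n\cap\gamma$, hence below $\gamma^*$ by $(\ddagger)$. This gives (I)--(III). By the induction hypothesis, $p_n\res\gamma_{n+1}$ has a pure $(X_n,\PP_{\gamma_n\gamma_{n+1}})$-semigeneric extension. Let $q_{n+1}$ be $q_n$ followed by a name for it. This completes the construction.

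Define $q$ on $[\beta,\gamma^*)$ as $\bigcup_n q_n$. For $\xi\in[\gamma^*,\gamma)$ let $q(\xi)$ name the passive condition with domain $\bigcap_n\dom(p_n(\xi))$ if this set is in $\mu_\xi$, and the trivial condition otherwise. On $[\gamma_n,\gamma_{n+1})$ give $q$ the label $2^n3^k$ where $q_{n+1}$ has the label $k$. Since $q$ is passive from $\gamma^*$ on, these labels show that $q$ is a pure condition of $\PP_{\beta\gamma}$.

We check by induction on $\xi\in[\beta,\gamma)$ that
\[q\res\xi\Vdash q(\xi)\le p_n(\xi)\quad\text{for all $n$ with }\gamma_n\le\xi.\]
For $\xi<\gamma^*$ this follows from (I) and (IV). Let $\xi\ge\gamma^*$ and take a generic for $\PP_{\beta\xi}$ containing $q\res\xi$. By induction every $p_n\res\xi$ lies in the corresponding part of the generic, so every $p_n(\xi)$ is pure. Suppose that some $p_m(\xi)$ is active, with label $k$. Choose $n>m,k$ and extend the generic to one for $\PP_{\beta\gamma}$ whose part above $\gamma_n$ contains $p_n$. This contradicts (III). So all $p_m(\xi)$ are passive. The intersection of their domains is in $\mu_\xi$ by (b), and hence $q(\xi)$ extends all of them.

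It follows that $q\le p$, and that $q$ forces every $p_n$ into the generic. By (II), $q$ is $(X,\PP_{\beta\gamma})$-semigeneric. This proves 1.

Under the hypothesis of 3, (A) or (B) holds without increasing $\beta$, and $\gamma$ has uncountable cofinality in $V[G_\beta]$. Then $\gamma^*<\gamma$, so the condition $q$ also proves 3.

For 2, suppose that $p\in\PP_{\beta\gamma}$ forces that $\omega_1$ is collapsed, or that a stationary set $S\in V[G_\beta]$ becomes nonstationary. Pick $\eta\in[\beta,\gamma)$ such that $p$ is pure on $[\eta,\gamma)$, and pass to $V[G_\eta]$ with $p\res\eta$ in the generic. By the induction hypothesis, $\omega_1$ and the stationarity of $S$ are preserved there. Now the pure condition $p\res[\eta,\gamma)$ contradicts Lemma \ref{basic}, because $\PP_{\eta\gamma}$ is purely semiproper by 1.
\end{proof}

\section{$\BMM^{++}$ holds}

Let $G$ be $\PP_\delta$-generic. Because of the full supports, we cannot appeal to the $\delta$-chain condition to see that the bookkeeping catches every parameter. The next lemma takes its place.

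\begin{Lemma}\label{capture}
Every subset of $\omega_1$ in $V[G]$ belongs to $V[G_\eta]$ for some $\eta<\delta$.
\end{Lemma}

\begin{proof}
First note the following. If $\gamma=\delta$ or $\cf^V(\gamma)=\omega_1$, then every condition in $\PP_\gamma$ has an extension which is pure and passive on a final segment. To see this, factor above the impure coordinates, apply part 3 of Proposition \ref{preservation} to the tail, and extend the lower part to decide where the final segment starts.

Let $\dot B$ name a function from $\omega_1$ to $2$ and let $p\in\PP_\delta$. We may assume that $p$ is pure and passive on $[\beta,\delta)$. For $\xi\in[\beta,\delta)$, $r\le p\res\xi$ in $\PP_\xi$ and $i<\omega_1$, choose a condition
\[s=s(\xi,r,i)\le r^\frown p\res[\xi,\delta)\]
and an ordinal $b(\xi,r,i)<\delta$ such that $s$ decides $\dot B(i)$, is pure on $[\xi,\delta)$, and is passive on $[b(\xi,r,i),\delta)$. For this apply Lemma \ref{prikry} and part 3 of Proposition \ref{preservation} in $V[G_\xi]$, and then extend $r$ to decide the value and the ordinal.

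As $\delta$ is inaccessible, there is an $\eta\in(\beta,\delta)$ of cofinality $\omega_1$ such that $b(\xi,r,i)<\eta$ whenever $\xi<\eta$. Let $D_i$ be the set of all $s(\xi,r,i)$ with $\xi<\eta$, and let $D=\bigcup_{i<\omega_1}D_i$. Then $|D|\le\lambda_\eta<\kappa_\eta$.

We claim that $\{s\res\eta:s\in D_i\}$ is predense below $p\res\eta$ for each $i$. Let $t\le p\res\eta$. After extending $t$, we may assume that it is pure and passive on $[\xi,\eta)$ for some $\xi\in[\beta,\eta)$. Put $s=s(\xi,t\res\xi,i)$. A common extension of $t$ and $s\res\eta$ is obtained by taking $s\res\xi$ and, at each $\zeta\in[\xi,\eta)$, the restriction of $s(\zeta)$ to $\dom(s(\zeta))\cap\dom(t(\zeta))$. This set is forced to be in $\mu_\zeta$, and the labels of $s$ can be kept. The claim follows.

Define $p'\le p$ as follows. Let $p'\res\eta=p\res\eta$. For $\zeta\ge\eta$ let $p'(\zeta)$ name the passive condition whose domain is the intersection of those sets $\dom(s(\zeta))$, $s\in D\cup\{p\}$, which are in $\mu_\zeta$. This is a pure condition by (b), so $p'\in\PP_\delta$.

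Every $s\in D$ is pure and passive on $[\eta,\delta)$. So if $u\le p'$ and $u\res\eta\le s\res\eta$, then $u\le s$, by induction on the coordinates. Now suppose that $p'\in G$. For each $i$ the claim gives an $s\in D_i$ with $s\res\eta\in G_\eta$. Any such $s$ is in $G$, and so decides $\dot B(i)$ correctly. Thus $p'$ forces that $\dot B\in V[\dot G_\eta]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The poset $\PP_\delta$ is ssp by Proposition \ref{preservation}. By (c), every ordinal below $\delta$ has size at most $\aleph_1$ in $V[G]$. By Lemma \ref{capture}, no wellorder of $\omega_1$ in $V[G]$ has type $\delta$. So $\delta=\omega_2^{V[G]}$.

In $V[G]$, let $\varphi$ be $\Sigma_1$, let $a\in H(\omega_2)$, and let $\SSS$ be an ssp poset which forces $\HH\models\varphi(a)$. By Lemma \ref{capture}, $a\in H(\omega_2)^{V[G_\eta]}$ for some $\eta<\delta$. Pick a $\PP_\eta$-name $\dot a\in V_\delta$ for $a$ and a stage $\xi\ge\eta$ with $h(\xi)=(\varphi,\dot a)$.

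Suppose that case (ii) applied at $\xi$. Then $V[G]$ is a generic extension of $V[G_\xi]$ by $\Col(\omega_1,2^{\kappa_\xi})*\dot\PP_{\xi+1,\delta}$. Some condition $(c,\dot p)$ of this poset forces that $\dot\SSS$ is ssp and forces $\HH\models\varphi(a)$. In $V[G_\xi]$ consider
\[\bigl(\Col(\omega_1,2^{\kappa_\xi})\res c\bigr)*\bigl((\dot\PP_{\xi+1,\delta}\res\dot p)*\dot\SSS\bigr).\]
The first factor is isomorphic to the collapse, and the second is ssp by Proposition \ref{preservation}. This poset forces $\HH\models\varphi(a)$. So the hypothesis of case (i) was met, a contradiction.

Hence case (i) applied, and $\HH\models\varphi(a)$ holds in $V[G_{\xi+1}]$. Since $\PP_{\xi+1,\delta}$ is ssp, it holds in $V[G]$ as well.
\end{proof}

A Woodin cardinal $\rho$ is Mahlo and is a limit of cardinals which are strong in $V_\rho$. So $V_\rho$ is a model of $\ZFC$ with an inaccessible limit of strong cardinals.

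\begin{Corollary}
If $\ZFC+\BMM^{++}$ is consistent, then it proves none of the following: there is an inner model with a Woodin cardinal; $\Delta^1_2$ determinacy; there is a precipitous ideal on $\omega_1$.
\end{Corollary}

\begin{proof}
By the preceding remark and Theorem \ref{main}, the first statement implies the consistency of $\ZFC+\BMM^{++}$, so G\"odel's second incompleteness theorem applies. The second statement implies the first by a theorem of Woodin (see \cite{KW}). Under $\BPFA$ the third implies the first by \cite{CS}.
\end{proof}

\chapter{$\BMM^{++}$ and a projective wellorder}

In this chapter we prove Theorem \ref{wo}. Assume that $M_1^{\#}$ exists, let $\rho$ be the Woodin cardinal of $M_1$, and let $N=V_\rho^{M_1}$. In $N$ fix an inaccessible limit $\delta$ of strong cardinals and form $\PP_\delta$. Let $G$ be $\PP_\delta$-generic over $M_1$. Then $N[G]$ is a model of $\ZFC+\BMM^{++}$ with $\omega_1=\omega_1^{M_1}$. It has the same reals as $M_1[G]$, so Fact \ref{mice} applies to it. From now on we work in $N[G]$.

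In \cite{Ho} the coding and the localization are added by separate forcings. In our model they are supplied by $\BPFA$, as in \cite{CF}.

\section{Coding the reals}

A \emph{ladder system} $\vec C$ assigns to every countable limit ordinal $\alpha$ a cofinal set $C_\alpha\subset\alpha$ of order type $\omega$. The coding of reals by triples of ordinals in \cite{CV} gives the following.

\begin{Fact}[Caicedo--Veli\v{c}kovi\'c]\label{cv}
Assume $\BPFA$ and let $\vec C$ be a ladder system. Then there is a $\Sigma_1$ formula $\sigma$ of the language of set theory such that the relation $H(\omega_2)\models\sigma(\vec C,x,y)$ is a wellorder of the reals.
\end{Fact}

Let $C_\alpha$ be the $<_{M_1}$-least cofinal subset of $\alpha$ of order type $\omega$. Write $x<y$ for the wellorder which Fact \ref{cv} gives for this $\vec C$.

For $\xi<\omega_1$ let $a_\xi\subset\omega$ be the set of codes of the finite initial segments of the $\xi$-th element of $2^\omega\cap M_1$. These sets are pairwise almost disjoint. A set $z\subset\omega$ determines a sequence $(z_\alpha:\alpha<\omega_1)$ of subsets of $\omega$ by
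\[n\in z_\alpha\iff z\cap a_{\omega\cdot\alpha+n}\text{ is finite}.\]
By $\MA$ and almost disjoint coding, every $\omega_1$-sequence of subsets of $\omega$ arises in this way. We use such a sequence to store a witness for $x<y$ in countable pieces.

\begin{Definition}\label{certificate}
A certificate for $(x,y)$ is a sequence whose $\alpha$-th term, for $\alpha<\omega_1$, is a triple $(T_\alpha,c_\alpha,(\pi_{\beta\alpha}:\beta<\alpha))$ such that:
\begin{enumerate}
\item $T_\alpha$ is a countable transitive model of $\mathsf{ZF}^-$ and ``$\omega_1$ exists'', $\omega_1^{T_\alpha}\ge\alpha$, $\{x,y,c_\alpha\}\subset T_\alpha$, and $T_\alpha\models\sigma(c_\alpha,x,y)$;
\item the maps $\pi_{\beta\alpha}:T_\beta\to T_\alpha$ are elementary, they commute, and $\pi_{\beta\alpha}(c_\beta)=c_\alpha$;
\item $c_\alpha=\vec C\res\omega_1^{T_\alpha}$.
\end{enumerate}
\end{Definition}

\begin{Lemma}\label{cert}
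$x<y$ holds if and only if there is a certificate for $(x,y)$.
\end{Lemma}

\begin{proof}
Suppose that $x<y$. Take an increasing chain $(X_\alpha:\alpha<\omega_1)$ of countable elementary submodels of $H(\omega_2)$ with $\alpha\cup\{x,y,\vec C\}\subset X_\alpha$. The transitive collapses, the images of $\vec C$ and the induced maps form a certificate.

Conversely, the direct limit of a certificate is wellfounded, since $\omega_1$ has uncountable cofinality. Let $T$ be its transitive collapse and let $c\in T$ be the common image of the $c_\alpha$. The limit map from $T_\alpha$ to $T$ fixes every set which is hereditarily countable in $T_\alpha$. So it fixes $x$ and $y$, and we have $\omega_1^T=\sup_\alpha\omega_1^{T_\alpha}=\omega_1$ and $c=\bigcup_\alpha c_\alpha=\vec C$. Thus $T\models\sigma(\vec C,x,y)$. As $\sigma$ is $\Sigma_1$ and $T\in H(\omega_2)$ is transitive, $x<y$ follows.
\end{proof}

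\section{The wellorder is $\Sigma^1_4$. Open questions}

\begin{proof}[Proof of Theorem \ref{wo}]
Let $I$ be the $\Pi^1_2$ set of Fact \ref{mice}, and identify each $m\in I$ with the initial segment of $M_1$ it codes. If $m$ contains a cofinal subset of $\alpha$ of type $\omega$, then it computes $C_\alpha$ correctly. If it has a $\xi$-th element of $2^\omega$, then it computes $a_\xi$ correctly. Any countably many of the sets $C_\alpha$ and $a_\xi$ are computed in this way by a single $m\in I$.

Let $\Theta(m,z,x,y)$ say that the following holds for every ordinal $\alpha$ of $m$ such that $m$ computes all $a_\xi$ with $\xi<\omega\cdot(\alpha+1)$.
\begin{itemize}
\item The reals $z_\beta$, $\beta\le\alpha$, decoded with these sets, are codes for triples which satisfy clauses 1 and 2 of Definition \ref{certificate}.
\item For $\beta\le\alpha$, if $m$ computes all $C_\nu$ with $\nu<\omega_1^{T_\beta}$, then $c_\beta$ is the sequence of these sets.
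\end{itemize}
This is a statement about countable structures coded by $m$ and $z$, and it is $\Delta^1_2$. By the previous paragraph, $(z_\alpha:\alpha<\omega_1)$ codes a certificate for $(x,y)$ if and only if $\Theta(m,z,x,y)$ holds for all $m\in I$. Every certificate is coded by some $z$. So Lemma \ref{cert} yields
\[x<y\iff\exists z\,\forall m\,\bigl(m\in I\rightarrow\Theta(m,z,x,y)\bigr).\]
The formula in brackets is $\Sigma^1_2$ and has no parameters. Hence $<$ is a lightface $\Sigma^1_4$ wellorder of the reals of $N[G]$.
\end{proof}

We finish with two problems. Theorem \ref{main} and \cite{Sch06} place the consistency strength of $\BMM$ between a strong cardinal and an inaccessible limit of strong cardinals. We have not proved an equiconsistency.

\begin{Question}
Does $\BMM$ imply that there is an inner model with an inaccessible limit of strong cardinals?
\end{Question}

Our iteration needs cardinals which are strong in the whole ground model. This is why we had to cut $M_1$ at its Woodin cardinal, and so the construction does not combine directly with the one in \cite{Ho}.

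\begin{Question}
Is there a model of $\BMM$ in which $\NS$ is saturated and the reals have a projective wellorder?
\end{Question}

\end{document}
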